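# Three-Dimensional Convex Hulls and Voronoi Diagrams in Optimal Deterministic Parallel Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the convex hull of n points in general position in R³ deterministically in O(log n) time with n processors on a CREW PRAM. Both the time and the work are optimal. The same bounds follow for planar Voronoi diagrams, Delaunay triangulations and Euclidean minimum spanning trees. The proof includes a deterministic optimal scheduler for multithreaded computations and a logarithmic-time planar separator algorithm.

## 1. Introduction

Goodrich [15] obtains MapReduce algorithms for geometric problems by simulating BSP and PRAM algorithms. His three-dimensional convex hull algorithm inherits its randomization from the algorithm being simulated. Behind this lies a question as old as parallel computational geometry [7, 1]: can three-dimensional hulls and planar Voronoi diagrams be computed deterministically as fast as one can sort? See [16] for a survey.

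The best previous bounds that I know are the following.

| Problem | Time | Work | Model | Source |
|---|---|---|---|---|
| 3D hull | O(log n) | O(n log n) | randomized CREW | Reif–Sen [22] |
| 3D hull | O(log n) | O(n^{1+δ}) | deterministic CREW | Amato–Preparata [4] |
| 3D hull | O(log² n) | O(n log n) | deterministic EREW | Amato–Goodrich–Ramos [3] |
| Voronoi | O(log n log log n) | O(n log n log log n) | deterministic CRCW | Cole–Goodrich–Ó'Dúnlaing [10] |

**Theorem 1.** The convex hull of n points in R³, no four coplanar, can be computed deterministically in O(log n) time on a CREW PRAM with n processors.

The problem requires Ω(n log n) work in the algebraic model. It requires Ω(log n) CREW time with any number of processors, because it can encode OR [11].

**Corollary 2.** The same bounds hold for the Delaunay triangulation, Voronoi diagram and Euclidean minimum spanning tree of n points in the plane, no four on a circle or line.

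For the corollary, lift the points to a paraboloid. For the spanning tree, apply the O(log n)-time, linear-processor algorithm of [6] to the Delaunay graph.

**Model.** As usual, processors perform exact arithmetic and comparisons on reals, with no floor function, and integer arithmetic on O(log n)-bit words. The address space has polynomial size and is initially zero. Logarithms are binary, and we omit roundings.

**Approach.** Randomized algorithms split the problem using a sample [8, 22]. Known deterministic ways to find such a sample take too much time or too much work. In the spirit of Cole's merge sort [9], we decompose larger and larger groups of points in a pipeline.

Each new decomposition uses slightly older decompositions of smaller groups as hints. A planarity argument (Lemma 6) shows that any two of our decompositions overlap sparsely. As a result, the hints supply a good sample and let us move points in bundles. The work is bounded only in total, not for each subproblem, so we also need the scheduler of Section 2.

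## 2. Deterministic scheduling

We describe algorithms using *threads*. A thread may compute, access shared memory, fork, and use *mailboxes*. A mailbox is written at most once and read at most once, and its reader waits until it has been written. Joins are implemented by mailboxes.

Two accesses to an ordinary cell, at least one of them a write, must be ordered by these dependencies. The *work* is the number of instructions executed. The *span* is the length of the longest chain of dependent instructions.

**Theorem 3.** A computation with work W and span D can be executed deterministically in O(W/P + D) time on a P-processor CREW PRAM.

Randomized work stealing achieves this bound [5], and our use of deques follows it. The best deterministic bound I know, for executing a tree, has an extra factor (log log log P)² on a CRCW PRAM [18].

*Proof.* Executing an instruction makes at most two instructions ready. The two parties to a mailbox record their arrival times in separate cells. The later one enables the read, with ties broken by a fixed rule. Each processor allocates memory from its own address range.

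Give the first instruction label 0. Give every other instruction the label of the instruction that enabled it, plus one. Labels are at most D.

Each processor keeps a deque of ready instructions. Labels are nondecreasing from front to back, and each label occurs at most twice. Let f(i) be the front label of processor i, or ∞ if its deque is empty.

Connect Θ(P) of the processors by a constant power of the Gabber–Galil expander [14]. It is given by Δ = O(1) permutations σ₁, …, σ_Δ, and every set of at most δP processors has at least 8 times as many neighbors, for a constant δ > 0. A *phase* has Δ + 1 steps.

- In step g ≤ Δ, every nonempty i with f(σ_g(i)) ≥ f(i) + 2 donates its front instruction to σ_g(i). The recipient executes it and pushes the newly ready instructions on its own front.
- In the last step, every nonempty processor executes its back instruction and pushes the newly ready instructions on its back.

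Both operations preserve the deque invariant. If more than δP deques are nonempty at the start of a phase, then at least δP instructions are executed. There are O(W/P) such phases.

Let Φ be the sum of 4^{−label} over all ready instructions. Executing an instruction with label d decreases Φ by at least 4^{−d}/2. Also Φ ≤ (8/3) Σ_i 4^{−f(i)}.

Consider a phase that starts with at most δP nonempty deques. Call a nonempty i *good* if, at the start, some neighbor j = σ_g(i) has f(j) ≥ f(i) + 2. Let A_d count the processors with f ≤ d, and let A′_d count those among them that are not good. Expansion gives 8A′_d ≤ A_{d+1}. Multiplying by 4^{−d} and summing shows that good processors contribute at least half of Σ_i 4^{−f(i)}.

Let i be good, with initial front label d. Then some neighbor of i executes an instruction with label at most d during the phase. Indeed, either i donates by step g, or f(j) has already dropped below d + 2, which means that j executed such an instruction.

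Each executed instruction is charged in this way by at most Δ processors, so Φ falls by a constant factor. Since Φ starts at 1 and is at least 4^{−D} until the end, there are O(D) such phases. ∎

It now suffices to achieve work O(n log n) and span O(log n). We use the following standard operations.

- **Prefix sums** take O(m) work and O(log m) span.
- **Sorting** takes O(m log m) work and O(log m) span. Use the AKS network [2] with mailboxes as wires. The PRAM lays out the networks for all power-of-two sizes up to O(n) beforehand, in O(log n) time.
- **Brute force** means m^{O(1)} work and O(log m) span. By testing all constant-size tuples, it constructs and triangulates a polytope in R³ given by m vertices or halfspaces. It also builds the Dobkin–Lipton search tree for m planes [12]. This tree has m^{O(1)} leaves and is searched in O(log m) time. The leaf reached determines the position of the query relative to every plane.

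## 3. Planar separators in logarithmic span

We use Frederickson's theorem [13]. For t ≤ m, the edges of an m-vertex planar graph can be divided into O(m/t) regions, each with at most t vertices, of which O(√t) are shared with other regions.

**Lemma 4.** There is a constant γ ∈ (0, 1/4) with the following property. Given a connected plane graph with at most m vertices, for m large, we can find a vertex set Σ and a partition of the other vertices into parts such that:

- no edge joins two different parts;
- Σ and every part have at most m^{1−2γ} vertices.

The algorithm is deterministic, with work m^{O(1)} and span O(log m).

*Proof.* Replace vertices by paths to get a plane graph G₀ with maximum degree 3 and O(m) vertices. It suffices to partition G₀ into sets of size at most √m while cutting m^{1−Ω(1)} edges. Then Σ consists of the original vertices whose paths touch a cut edge.

**One randomized round.** Let G be a connected plane graph with maximum degree 3 and |G| vertices. Let q be a large constant.

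(a) Perform star contractions, as in Czygrinow, Hańćkowiak and Wawrzyniak [23]. Each current supervertex selects the neighbor with which it shares the most edges, and flips a coin. It merges into that neighbor if it has tails and the neighbor has heads.

Simple planar graphs have orientations with outdegree at most 3. Hence one step removes, in expectation, at least 1/12 of the edges between supervertices. After O(log q) steps we have connected *zones* of bounded size, with at most |G|/q⁴ edges between zones in expectation.

(b) In each zone with more than q² vertices, take Frederickson's division with t = q². The initial *clusters* of a zone are its shared vertices, as singletons, and the components of the rest. Break every cluster that touches an edge between zones into *frozen* singletons. In expectation there are O(|G|/q²) of these.

Give every other cluster a *mass* equal to the number of edges leaving it. Each mass is O(q), and the total is O(|G|/q). An unfrozen cluster is *light* if its mass is below q.

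(c) Merge adjacent light clusters while possible, adding their masses. Then merge light clusters with identical sets of neighboring clusters while possible. All merges take place inside zones, and the simple quotient graph remains planar.

In expectation, O(|G|/q²) clusters are not light. The light clusters form an independent set with distinct neighborhoods. By Euler's formula, their expected number is O(|G|/q² + 1).

(d) Replace the vertices of the simple quotient by paths, obtaining a connected plane graph G′ with maximum degree 3.

Each cluster has at most κ = O(q) leaving edges. For q large,

E|G′| ≤ |G|/(4κ) + O(1).

A round needs O(1) steps of communication between neighbors. With one thread per vertex, each round adds O(1) to the span.

**Iteration.** After i rounds we have a graph G_i. Map G₀ to G_i by sending each cluster, in every round, to the first vertex of its path. The fibers of this map have size at most c₁^i, for a constant c₁ ≥ κ.

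For each edge of G₀ that joins different fibers, maintain a *route*: a connected vertex set in G_i containing the images of both ends. Initially each vertex lies on at most 3 routes. In a round, a route inside one cluster is dropped. Any other route is replaced by the paths of the clusters it meets. It meets each of these clusters at an endpoint of a leaving edge, so the number of routes per vertex grows by at most a factor κ.

Thus at most 3κ^i|G_i| edges of G₀ are cut. It suffices to obtain

|G_i| ≤ (2κ)^{−i}|G₀| + O(1) for some i = Θ(log m) with c₁^i ≤ √m.  (1)

**Derandomization.** Divide the rounds into blocks of length J = c₃ log log m. Put M = 2^{c₂J}. The constant c₂ is chosen large, and then c₃ is chosen small.

At the start of a block, hash the O(log m)-bit vertex names to M³ colors. A standard family, which reduces modulo a random prime and then applies a universal hash, has (M log m)^{O(1)} members and pairwise collision probability O(M^{−3}).

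Label each vertex (color, suffix, name), with the suffix initially empty, and break all ties by labels. A new vertex takes the smallest label in its cluster and appends its position on the path to the suffix. Its random bits are read from a table T indexed by (color, suffix). The table has M^{O(1)} bits.

Consider a connected plane graph F with at most M vertices, all of different colors. For uniformly random T, the expected output size after J rounds is at most

(4κ)^{−J}|F| + O(1).

There are 2^{M^{O(1)}} such colored graphs, and their output sizes are M^{O(1)}. By Hoeffding's inequality and a union bound, as in Newman [21], some list of M^{O(1)} tables satisfies this bound on average over the list, for every F at once. For c₃ small, exhaustive search finds such a list within our work and span bounds.

Now let G be the graph at the start of the block. For the analysis only, delete O(|G|/√M) edges so that its components have at most M vertices. This leaves O(|G|/√M + 1) components.

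Rounds are local. If two labeled inputs differ at x vertices, their outputs after one round differ at O(x) vertices. So the deletion changes the final size by at most 2^{O(J)}|G|/√M. A component has a color collision with probability O(1/M), and it always grows by at most a factor 2^{O(J)}. For c₂ large, some hash function and some listed table therefore give output size at most

2(4κ)^{−J}|G| + O(1).

There are 2^{O(J)} choices per block, hence m^{O(1)} sequences of choices in all. One of them satisfies (1). Run all sequences in parallel, and select the one that cuts the fewest edges. ∎

## 4. Geometric tools

Let S be the input. Fix four input points S₀, and place the origin inside their tetrahedron. A point p **cuts** a point x if p·x > 1. The *plane of p* is {x : p·x = 1}. Define

P(H) = {x : no member of H cuts x},

cap(p, H) = {x ∈ P(H) : p cuts x}.

The vertices of P(S) correspond to the facets of conv S. No four input planes have a common point. We repeatedly use the fact that the vertices of a convex polytope lying in an open halfspace induce a connected subgraph of its edge graph.

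### 4.1 Nets with some extra work

The next lemma uses standard techniques [8, 17]. We include the proof because we need it for threads.

**Lemma 5.** Fix A and ε ∈ (0, 1), and let r be large. Given a multiset Q of at most r^A input points, we can find a set R with S₀ ⊆ R ⊆ S and |R| ≤ r/2 such that every x ∈ P(R) is cut by at most r^{ε−1}|Q| members of Q. The work is O((|Q| + r) r^ε) and the span is O(log r).

*Proof.* Let u = r^ν be a power of two, where ν is a sufficiently small constant depending on ε. A multiset of u⁴ points has O(u¹²) subsets defined by halfspaces.

Sample from it h-wise independently, for a suitable even h = O(1/ε). The h-th moment inequality gives two bounds:

- A sample of size u³ misestimates a given density by more than 1/u with probability O(u^{−h/2}).
- A sample of size u^{1+ε/2} misses a given subset of density at least 1/u with probability O(u^{−εh/4}).

Trying all u^{O(h)} seeds finds a sample of either kind that is good for all halfspaces.

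Replicate the points of Q nearly equally until the size is a power of u, at least u⁴. This changes densities by at most a factor 2. Repeatedly replace blocks of u⁴ points by samples of the first kind. After O(1) repetitions, u⁴ points remain, and we take a sample R₀ of the second kind. Every halfspace missing R₀ contains O(|Q|/u) members of Q. The work so far is |Q| u^{O(1/ε)}.

Triangulate P(S₀ ∪ R₀) into O(u^{1+ε/2}) tetrahedra. For each one, list the O(|Q|/u) members of Q that cut one of its vertices. Recurse on these lists to the constant depth j = ⌊(1 − ε/2)/ν⌋. Let R consist of S₀ and all the samples R₀.

Then |R| = O(u^{(1+ε/2)j}) ≤ r/2. For x ∈ P(R), all members of Q that cut x belong to a single final list, of size O(|Q|/u^j) ≤ r^{ε−1}|Q|. The lists have total size O(|Q| r^{ε/2}), which gives the work bound. ∎

### 4.2 Boxes

A **box** is a triple (X, H, C), where X, H ⊆ S and C ⊆ P(H) is a convex polytope, such that

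∅ ≠ cap(p, H) ⊆ C for every p ∈ X.

We call H its *halo* and C its *territory*. We often name a box by its point set, writing H_X and C_X. Every point of a box cuts a vertex of its territory.

Two boxes are **compatible** if no point of either box cuts any point of the other's territory.

**Lemma 6 (sparse covers).** Let 𝒴 be a family of pairwise compatible boxes whose territories have at most ρ vertices each. Let V ⊂ R³ be finite. There are subsets V_Y ⊆ V, for Y ∈ 𝒴, with

Σ_Y |V_Y| = O(ρ(|𝒴| + |V|)),

such that every p ∈ Y that cuts a point of V also cuts a point of V_Y.

*Proof.* Number the vertices of each territory, and do the following for each i ≤ ρ. Let u_Y be the i-th vertex of C_Y, provided it exists and some point of Y cuts it. By compatibility these vertices are distinct. Call their set U.

Form a graph on U ∪ V. Take the edges of conv(U ∪ V), and join each non-vertex to at most four vertices whose hull contains it. This graph has O(|U| + |V|) edges, and the points in any open halfspace induce a connected subgraph. Add to V_Y every point of V that is equal or adjacent to u_Y.

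Suppose p ∈ Y cuts a point of V. Choose i so that p cuts u_Y. By compatibility, p cuts no other point of U. By connectivity, p cuts a point of V equal or adjacent to u_Y. ∎

The sets V_Y appear only in the analysis.

**Lemma 7 (splitting a box).** Let (X, H, C) be a box, let R ⊆ S, and put D = C ∩ P(R). Partition the vertices of D into Σ, F₁, F₂, …, with no edge between different sets F_i. Let

- X_i be any set of points of X that cut a vertex of F_i and no vertex of Σ;
- H_i be the members of H ∪ R whose planes contain a vertex of F_i;
- C_i = conv(F_i ∪ Σ).

Then the triples (X_i, H_i, C_i) are pairwise compatible boxes, with C_i ⊆ C and |H_i| ≤ 3|F_i|. Moreover, a point of X ∖ R that cuts no vertex of D is not a vertex of conv S.

*Proof.* For p ∈ X we have cap(p, H) ⊆ C ⊆ P(H). So cap(p, H ∪ R) is exactly the part of D cut by p. If it is empty, then p ∈ conv(H ∪ R ∪ {0}). Also p ∉ H, because cap(p, H) is nonempty. This proves the last claim.

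Let p ∈ X_i. By connectivity, all vertices of D cut by p lie in F_i. This gives compatibility. The part of D cut by p lies in the hull of these vertices and their neighbors, hence in C_i. Clearly C_i ⊆ D ⊆ P(H_i).

It remains to show that cap(p, H_i) = cap(p, H ∪ R). Suppose y belongs to the first set but not the second. Walk toward y from a point of the second set. The last point z of the walk in P(H ∪ R) lies on the plane of some q ∈ H ∪ R that cuts y.

The point z is cut by p, so it lies in D. The face of D on the plane of q therefore has a vertex cut by p. Hence q ∈ H_i, which contradicts y ∈ P(H_i). ∎

## 5. The pipeline

**Proposition 8.** There is a constant δ > 0 such that, for large n = |S|, we can compute disjoint subsets Z ⊇ S₀ and X₁, …, X_t of S, with t ≥ 1, satisfying the following.

1. Their union contains all vertices of conv S.
2. Every |X_i| is at most n^{1−δ}, and t|Z| ≤ n^{1−δ}.
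3. No point of P(Z) is cut by members of two different sets X_i.

The work is O(n log n) and the span is O(log n).

### 5.1 Parameters and nodes

Let c ≥ 2 be an absolute exponent large enough for the brute-force computations below and for Lemma 4. Set

θ = γ/(100c),  η = θγ/20,  ε = ηγ/12.

Let s₀ be a sufficiently large constant. Define s_{k+1} = s_k^{1+η} and λ_k = log s_k. Let k* be the first index with s_{k*} ≥ n. Let π_k be the largest power of two that is at most ηλ_k/16.

A **node** is a pair (k, a), where 0 ≤ k ≤ k* and a is a multiple of π_k with 0 ≤ a ≤ ⌈log n⌉. We call k its *level*. For k < k*, its *parent* is the node (k+1, a′) with a′ ≤ a < a′ + π_{k+1}.

Level k has O((log n)/λ_k) nodes, so there are O(log n) nodes in all.

The **groups** of (k, a) are the consecutive blocks of 2^{a+π_k} input points. They refine the groups of its parent. Informally, a is time, and level k splits the current groups into boxes of size s_k.

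Each node gives every point a *record*: a pointer to a box containing it, or **asleep**, or **dead**. Dead points are certified not to be hull vertices. Sleeping points are set aside for this node and its descendants. At every node, S₀ is asleep and the points inside conv S₀ are dead.

A node is *trivial* if min(n, 2^{a+π_k}) ≤ s_k. There, the remaining points of each group form one box, with halo S₀ and territory P(S₀). All nodes of level k* are trivial.

Write s = s_k and λ = λ_k. We maintain the following invariants.

- **(I1)** Each box lies within a group. Boxes in the same group are pairwise compatible.
- **(I2)** Each box has at most s points, at most s^θ halo points, and at most s^θ territory vertices.
- **(I3)** A nontrivial node has at most n s^{η/2−1} boxes.
- **(I4)** O(n s^{−9η}) points are asleep.

**Hints.** Let α > 0 be a small absolute constant, specified in Step 1. Call level k *high* if s₀ ≤ λ^α ≤ s^{γ/12}. All but O(1) levels are high.

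At a high level, let b = s_{k′} be the largest s_j that is at most s^{γ/12}. Let w = s_{k″} be the largest s_j that is at most λ^α. Then

s^{γ/24} ≤ b ≤ s^{γ/12} and λ^{α/2} ≤ w ≤ λ^α.

A nontrivial high node (k, a) has a **coarse hint** (k′, a − π_k) and a **fine hint** (k″, a − π_k). Both are descendants of (k, a − π_k), and the fine hint equals or descends from the coarse one. We call their boxes *coarse* and *fine*. Every fine box will be contained in a coarse box.

Put K = s^{η/4}, so that 2^{2π_{k+1}} ≤ K. A group of the parent contains at most K groups of the node or of either hint. Two consequences follow from the group sizes: the hints exist and are nontrivial, and children of nontrivial nodes are nontrivial.

Other levels use no hints. There we put b = 0 and treat every point as having no coarse or fine box.

### 5.2 Processing a nontrivial node

Put r = s_{k+1}^θ = s^{θ(1+η)}. A point that is dead at the parent or at a hint is dead here. Any other point asleep at the parent is asleep here.

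Let (X, H, C) be a box of the parent, with dead points removed. All such boxes are processed independently.

**Step 1: form bundles.** We use Matoušek's partition theorem [20]. For 2 ≤ σ < m, any m points in R³ can be partitioned, in deterministic polynomial time, into classes of size between σ and 2σ. Each class is enclosed in a simplex, and any plane crosses O((m/σ)^{2/3}) of the simplices. Clipping to a bounding box makes each enclosure a polytope with O(1) corners.

For each fine box Y, apply this to X ∩ Y with σ = √w. Call the classes *bundles*. If |X ∩ Y| ≤ √w, use singletons instead. Points without a fine box also form singleton bundles. A singleton is its own enclosure.

One thread per fine box does this sequentially for all X that meet it. Choose α so that its time w^{O(1)} is O(√λ).

Sort the bundles of X by their coarse boxes. This yields the family 𝒴 of coarse boxes that meet X, and the set X⁰ of points of X without a coarse box.

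**Step 2: choose a sample.** Let Q be the multiset union of the halos H_Y for Y ∈ 𝒴. Define

μ = r^{ε−1}(|X| + b|Q|) + bK and L_X = r^{1−γ}μ.

If L_X > s/4, put all of X to sleep and stop. Otherwise apply Lemma 5 to X⁰ and to Q, both of size at most s², and let R be the union of the two results.

Construct D = C ∩ P(R), which has O(r) vertices. Apply Lemma 4 to its graph. The separator Σ and every part have at most r^{1−γ} vertices.

**Step 3: remove points that may cut Σ.** For a vertex v of D, call Y ∈ 𝒴 *suspect for v* if either

- some member of H_Y cuts v, or
- Y is the first box of its hint group in 𝒴 whose territory contains v.

Put to sleep all points of X in boxes that are suspect for some v ∈ Σ.

Build the search tree for the planes {z : z·v = 1}, where v ranges over the vertices of D. Mark the leaves whose points cut a vertex of Σ. Search for each point of X⁰, and put it to sleep if its leaf is marked.

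**Step 4: assign points to vertices.** For each tuple of O(1) leaves, tabulate a vertex of D that is cut by the points of all those leaves, if there is one.

Locate the corners of each remaining bundle. If they cut a common vertex, then every point of the bundle cuts it, and we assign the bundle to that vertex.

Otherwise the bundle *fails*. Split it into singletons and locate them individually. Assign each to a vertex that it cuts. A point that cuts no vertex is put to sleep if it belongs to R, and is declared dead otherwise.

**Step 5: form new boxes.** Give each part the load

(number of points assigned to it)/s + 4(number of its vertices)/s^θ.

We show below that every load is at most 1/2. Using prefix sums, pack the parts into bins F_i of load at most 1. The number of bins is at most one plus twice the total load.

Form the boxes of Lemma 7. Split each point set according to the groups of the current node, keeping the same halo and territory, and discard empty boxes. Counting and moving the points is done by sorting bundles.

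### 5.3 The invariants hold

The parent has at most 2n/s boxes. For a nontrivial parent this follows from (I3). For a trivial parent it follows from the group size.

**Claim 9.** For σ ∈ {b, w}, the number of intersecting pairs consisting of a parent box and a box of the corresponding hint is O(nσ^{2θ−1}).

*Proof.* Fix a hint group. Apply Lemma 6 to its boxes, taking V to be all territory vertices of the parent boxes in the enclosing parent group.

A point p ∈ X ∩ Y cuts a point of V_Y. By compatibility, that point belongs to C_X and to no other territory of this parent group. Hence Y meets at most |V_Y| parent boxes.

Each parent group is used at most K times. By (I2) and (I3), the total is

O(σ^θ(nσ^{η/2−1} + Kr·n/s)) = O(nσ^{2θ−1}),

since Kr ≤ √s and σ ≤ √s. ∎

In particular, summing over parent boxes at a high level,

Σ_X |Q| = O(nb^{3θ−1}).  (2)

**Claim 10.** If p ∈ X ∩ Y cuts a vertex v of D, where Y ∈ 𝒴, then Y is suspect for v. The boxes suspect for v, together with the points of X⁰ that cut v, contain at most μ points.

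*Proof.* If no member of H_Y cuts v, then v ∈ cap(p, H_Y) ⊆ C_Y. By compatibility, v lies in no other territory of that hint group. So Y is suspect in either case.

Since v ∈ P(R), at most r^{ε−1}|Q| boxes are suspect for the first reason. At most K are suspect for the second. Each has at most b points. Finally, at most r^{ε−1}|X| points of X⁰ cut v. ∎

Thus no point surviving Step 3 cuts a vertex of Σ, and Lemma 7 applies. It justifies the deaths in Step 4. It also gives (I1), because new point sets and territories are contained in those of their parent boxes.

By Claim 10, a part receives at most L_X ≤ s/4 points. It has at most r^{1−γ} ≤ s^θ/16 vertices. So its load is at most 1/2. A bin has at most s points and s^θ/4 vertices, and |Σ| ≤ s^θ/16. This gives (I2).

The number of new boxes is at most

K Σ_X O(|X|/s + r/s^θ) = O(n s^{−1+η/4+θη}).

For s₀ large, this gives (I3).

For (I4), note that b^{3θ} ≤ r^{γ/4} and ε ≤ γ/4. By (2),

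Σ_X L_X = O(n r^{ε−γ+γ/4} + rbK·n/s) = O(n s^{−10η}).

The same bound holds without hints, since then Q is empty.

Step 2 puts X to sleep only when |X| ≤ s^{1+η} < 4s^η L_X. Step 3 puts at most L_X points to sleep, and Step 4 at most r. So O(n s^{−9η}) points are newly put to sleep. This estimate used only (I1)–(I3). Summing it over the node and its ancestors proves (I4).

### 5.4 Work

A node that is trivial or not high costs O(n). Consider a nontrivial high node.

**Polytopes and suspects.** Polytopes, separators, search tables and new halos cost O(r^c) per parent box. This is O(n) in total.

Finding suspects costs O(r^c) per intersecting pair of a parent box and a coarse box. Since r^c ≤ √b, Claim 9 bounds this by O(n).

**Nets.** Invariant (I4) at the coarse hint gives Σ_X |X⁰| = O(nb^{−9η}). Also r^ε ≤ b^{2η}. Together with (2), this bounds all calls to Lemma 5 by O(n).

**Bundles.** Constructing bundles costs O(n√λ). Searching and sorting cost O(λ) per bundle, including the singletons created by failures.

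By Claim 9 and (I4), the initial number of bundles is

O(nw^{2θ−1/2} + nw^{−9η}).

We next count the points in failed bundles that do cut a vertex of D. Fix X. In each of at most K hint groups, apply Lemma 6 to the fine boxes meeting X, with V the vertex set of D. Call the resulting sets V_{X,Y}. By Claim 9,

Σ_{X,Y} |V_{X,Y}| = O(w^θ(nw^{2θ−1} + Kr·n/s)) = O(nw^{3θ−1}).

Suppose a point of a failed bundle in X ∩ Y cuts a vertex of D. Then it cuts some v ∈ V_{X,Y}. Some corner of the bundle does not cut v. So the enclosure is crossed by the plane z·v = 1 + ξ, for all sufficiently small ξ > 0.

One plane crosses O(w^{1/3}) enclosures of X ∩ Y, and their bundles contain O(w^{5/6}) points. Hence there are O(nw^{3θ−1/6}) such points in total.

Every other point of a failed bundle belongs to R or is newly declared dead. The members of the sets R cost O(λrn/s) = O(n).

Since w ≥ λ^{α/2}, the node therefore costs O(nλ^{1−ζ}) for a constant ζ > 0, plus O(λ) for each newly dead point.

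**Summation.** A point that is dead at (k, a) is dead at all descendants of that node. These include the hints of (k, a + π_k), so the point stays dead at all later nodes of level k. Thus it is newly declared dead at most once per high level.

The numbers λ_k grow geometrically. The total work is therefore

O(n log n) + Σ_k O(nλ_k^{1−ζ}(log n)/λ_k + nλ_k) = O(n log n).

### 5.5 Span

There are no global barriers between nodes. When a box is created, it starts a thread for each child node and for each node that uses it as a fine box. There is also one thread for each pair of a point and a node, which handles inherited sleep and death.

Records and bundles are passed through mailboxes. Each receiving node needs O(1) mailboxes per point. A thread waits only for information about its own points.

A node of level j serves O(λ_j) other nodes. It has at most two children. It is a hint for at most one node of each level k, and only when λ_k ≤ s_j^{O(1)}, that is, when k = O(λ_j).

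Every computation for a box of level k involves s_k^{O(1)} objects. So, for some constant c₀, a node has delivered all its records within span c₀λ_k after its parent and hints have delivered theirs.

Let T₀ = O(log n) cover initialization and the trivial nodes. Since Σ_{j≤k} λ_j = O(π_k), there is a constant M such that Mπ_k ≥ c₀ Σ_{j≤k} λ_j for all k. Define

T(k, a) = T₀ + Ma + c₀ Σ_{j=k}^{k*} λ_j.

The value of T at the parent is at most T(k, a) − c₀λ_k. Its value at either hint is at most

T(k, a) − Mπ_k + c₀ Σ_{j<k} λ_j ≤ T(k, a) − c₀λ_k.

By induction, node (k, a) finishes by T(k, a) = O(log n).

### 5.6 Proof of Proposition 8

Take the last node of level k = k* − 2. It is nontrivial and has a single group. Moreover,

s^{1+η} < n ≤ s^{(1+η)²}.

By (I3), it has t ≤ s^{3η} boxes. If it has none, add an empty one.

Let Z consist of its sleeping points and all its halos. Let the X_i be its boxes with the points of Z removed. Property 1 holds because all other points are dead.

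We have |X_i| ≤ s, and

t|Z| = O(n s^{−6η} + s^{6η+θ}).

This gives Property 2.

Finally, P(Z) ⊆ P(H_i) for every box. A point of P(Z) cut by a member of X_i therefore lies in C_i. By compatibility, no member of another X_j cuts it. This is Property 3. ∎

## 6. Proof of Theorem 1

Solve instances of constant size directly. Otherwise apply Proposition 8, and recursively compute the vertices of each P(Z ∪ X_i) in parallel. Represent a vertex by its three defining input points. By Property 1, points outside Z and the X_i can be ignored.

We claim that the vertices of P(S) are exactly

- (a) the vertices of some P(Z ∪ X_i) that have a defining point in X_i, and
- (b) the vertices defined by three points of Z that occur in all t subproblems.

Exactly three input planes pass through any of these vertices, and their normals are linearly independent. A small displacement can therefore violate any chosen subset of the three constraints while preserving the others.

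Let x be of type (a), with defining point p ∈ X_i. Arbitrarily close to x there are points of P(Z) cut by p. By Property 3, no member of another X_j cuts x. So x is a vertex of P(S). Vertices of type (b) clearly belong to P(S).

Conversely, a vertex of P(S) cannot have defining points in two different sets X_i, since a nearby point of P(Z) would be cut by both. It is therefore of type (a) or (b). This proves the claim.

Sorting the O(n) triples identifies both types. A further sort by pairs of defining points gives the adjacencies.

The subproblem sizes satisfy n_i ≤ 2n^{1−δ} and Σ n_i ≤ n + n^{1−δ}. For large n, it follows that

Σ n_i log n_i ≤ (1 − δ/2) n log n and max_i log n_i ≤ (1 − δ/2) log n.

Both costs decrease geometrically down the recursion. The total work is O(n log n), and the span is O(log n). Theorem 3 with P = n completes the proof. ∎

**Limitations.** The constants are very large, and the algorithm uses concurrent reads. I do not obtain the same bound on an EREW PRAM, nor a deterministic O(log_B n)-round MapReduce algorithm for every buffer size B. For related work on scheduling tree computations with little space, see [19].
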